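\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\psum}{\sideset{}{^*}\sum}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\title{The David--Meisner Conjecture for Hecke $L$-functions of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\ell\ge3$ and let $F$ be a global field containing a primitive $\ell$-th root of unity. We evaluate the first moment of $L(s,\chi)$ over the $\ell$-th order residue symbols of squarefree conductor, with a power saving at every $s$ with $\Re(s)>0$. There is a phase transition at $s=1/\ell$. This proves the conjecture of David and Meisner, previously known only for cubic characters. It also gives Hamdar's conjectured second term $Q^{1+1/\ell-s}$ on both sides of the transition.

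Over number fields and for all $\ell\ge4$, the error at $s=\frac12$ is $O(Q^{11/17+\epsilon})$, which separates the second term for quartic, quintic and sextic characters. For $\ell$-th power free moduli ordered by norm, we obtain the two-term formula for every $\ell$ in the whole open critical strip, with error $O(Q^{1/2+\epsilon})$ at the centre.

No information on the coefficients of metaplectic theta functions is used. The main ingredient is a variance formula on the space of lattices, twisted by the residue symbol. It bounds the sums produced by the sieve with an exponent that does not depend on $\ell$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

For characters of a fixed order $\ell\ge3$, the first moment of $L(\frac12,\chi)$ is expected to be proportional to the size of the family, whatever the value of $\ell$. David and Meisner \cite{DM} proposed that the order becomes visible to the left of the central point, where the moment should gain a logarithm at $s=1/\ell$. They proved this for $\ell=3$ over rational function fields. Hamdar \cite{Ham} stated the conjecture over number fields and proved it for $\ell=3$ over $\mathbb Q(\sqrt{-3})$.

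We first describe the families. Let $F$ be a global field containing a primitive $\ell$-th root of unity, and identify the $\ell$-th roots of unity in $F$ with those in $\mathbb C$. Let $S$ be a finite nonempty set of places containing the archimedean places and those dividing $\ell$. Put $F_S=\prod_{\nu\in S}F_\nu$, and fix a class $\Sigma$ in the finite group $H=F_S^\times/F_S^{\times\ell}$.

Each primitive Hecke character with $\chi^\ell=1$ is the residue symbol $\chi_a=\sym{a}{\cdot}$ of a unique $a\in F^\times/F^{\times\ell}$. We set $\fq_\chi=\prod_{\fp\notin S}\fp^{e_\fp}$, where $0\le e_\fp<\ell$ and $e_\fp\equiv \operatorname{ord}_\fp(a)\pmod\ell$. For $2\le k\le\ell$, let
\[
\cF_{\ell,k}=\{\chi_a:\ a\in\Sigma,\ \ \fq_{\chi_a}\ne(1)\text{ is $k$-th power free}\},\qquad \cF_\ell=\cF_{\ell,2}.
\]
A character in $\cF_\ell$ has order $\ell$, and its conductor is $\fq_\chi$ times a fixed factor supported on $S$. Hamdar's family is the case $F=\mathbb Q(\sqrt{-3})$, $S=\{\infty,(\sqrt{-3})\}$, $\Sigma=1$. A rational function field with $S=\{\infty\}$ gives the symbols attached to monic squarefree polynomials. The families of \cite{DIPP} are finite unions of the $\cF_{\ell,2}$ or of the $\cF_{\ell,\ell}$.

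Throughout, $W$ is a smooth function of compact support in $(0,\infty)$, and $\widetilde W(w)=\int_0^\infty W(t)t^{w-1}dt$. We write $\sigma=\Re(s)$.

\begin{conjecture}[David--Meisner, see {\cite[Conjecture 1.1]{Ham}}]\label{conj}
Let $F$ be a number field and $\ell\ge3$. As $Q\to\infty$, the sum $\sum_{\chi\in\cF_\ell}L(s,\chi)W(N\fq_\chi/Q)$ is asymptotic to a constant times $Q$ if $\frac1\ell<s<1$, and to a constant times $Q\log Q$ if $s=\frac1\ell$.
\end{conjecture}

Hamdar refined this in \cite[Conjecture 1.5]{Ham}. He predicted a second term of size $Q^{1+1/\ell-s}$, which overtakes the first when $\sigma<1/\ell$.

We prove Conjecture \ref{conj} for all $\ell$ and all $F$. Let $\zeta^S$ be the zeta function of $F$ without its factors at $S$, and let $\zeta_S^*$ be its residue at $1$. Let $L_S(s)$ be the product of the Euler factors of $L(s,\chi)$ at the nonarchimedean places of $S$; it depends only on $\Sigma$. For $\sigma>0$ define
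\begin{equation}\label{C}
C_k(s)=\frac{\zeta_S^*}{\ell^{\#S}\zeta^S(k)}\,L_S(s)\,\zeta^S(\ell s)\prod_{\fp\notin S}\left(1-\frac{N\fp^{k-1}-1}{N\fp^{k}-1}\,N\fp^{-\ell s}\right).
\end{equation}
The product converges absolutely and has no zeros. So $C_k(s)\neq0$ for $\sigma>1/\ell$, and $C_k$ has a simple pole at $s=1/\ell$, whose residue we call $c_k$. Put
\begin{equation}\label{theta}
\theta(\sigma)=\begin{cases}\max\{\frac12,\ 1-\frac{2\sigma}3\}&\ell=3,\\[1mm]
\max\{\frac12,\ \frac{16-10\sigma}{17},\ 1-\frac{3\sigma}4\}&\ell\ge4,\end{cases}
\qquad
\sigma_0=\begin{cases}\frac56&\ell=3,\\[1mm]
\min\{\frac{\ell+17}{7\ell},\frac4\ell\}&\ell\ge4.\end{cases}
\end{equation}
Then $\theta(\sigma)<1$ for all $\sigma>0$, and $\theta(\sigma)<1+\frac1\ell-\sigma$ exactly when $\sigma<\sigma_0$.

\begin{theorem}\label{main}
Let $F$ be a number field, $\ell\ge3$, $k=2$ and $\epsilon>0$. For fixed $s\ne\frac1\ell$ with $\sigma>0$,
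\begin{equation}\label{asym}
\sum_{\chi\in\cF_{\ell,k}}L(s,\chi)W\Big(\frac{N\fq_\chi}Q\Big)=C_k(s)\widetilde W(1)Q+D_k(s)\widetilde W\big(1+\tfrac1\ell-s\big)Q^{1+\frac1\ell-s}+O\big(Q^{\theta(\sigma)+\epsilon}\big),
\end{equation}
where the second term is omitted if $\sigma\ge\sigma_0$. The function $D_k$ does not depend on $W$. It is holomorphic in $0<\sigma<\sigma_0$, except for a simple pole at $s=\frac1\ell$ with residue $-c_k\ne0$.

At $s=\frac1\ell$ there is a constant $c_{k,W}'$ such that
\begin{equation}\label{trans}
\sum_{\chi\in\cF_{\ell,k}}L\big(\tfrac1\ell,\chi\big)W\Big(\frac{N\fq_\chi}Q\Big)=c_k\widetilde W(1)\,Q\log Q+c_{k,W}'\,Q+O\big(Q^{\theta(1/\ell)+\epsilon}\big).
\end{equation}
\end{theorem}

This gives Conjecture \ref{conj}, with nonzero constants whenever $\widetilde W(1)\ne0$. For $0<\sigma<\sigma_0$ it also gives both terms of Hamdar's conjecture, together with their exchange of roles. On the line $\sigma=1/\ell$, the logarithm occurs only at the real point. Since $D_k$ has a pole, it is nonzero outside a discrete set. We do not decide whether it vanishes at a prescribed point such as $s=\frac12$.

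\begin{remark}
For every $\ell\ge4$, Theorem \ref{main} gives
\[
\sum_{\chi\in\cF_\ell}L\big(\tfrac12,\chi\big)W\Big(\frac{N\fq_\chi}Q\Big)=C_2\big(\tfrac12\big)\widetilde W(1)Q+D_2\big(\tfrac12\big)\widetilde W\big(\tfrac12+\tfrac1\ell\big)Q^{\frac12+\frac1\ell}+O\big(Q^{11/17+\epsilon}\big),
\]
where the second term is present for $\ell=4,5,6$. The previous exponent is $\frac{2\ell+3}{2\ell+6}$, due to Diaconu, Ion, Pa\c sol and Popa \cite[Theorem B]{DIPP} for fields containing the $2\ell$-th roots of unity. It tends to $1$ as $\ell$ grows, and it exceeds $\frac12+\frac1\ell$ for every $\ell\ge4$.
\end{remark}

When squares are allowed in the modulus, we obtain the second term at the centre for every $\ell$.

\begin{theorem}\label{kfree}
Let $3\le k\le\ell$. Put $\vartheta=\frac3{2k}$ if $k<\ell$, and $\vartheta=\frac1\ell$ if $k=\ell$. Then Theorem \ref{main} holds for $\cF_{\ell,k}$ with
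\[
\theta(\sigma)=\max\{\vartheta,\ 1-\sigma\},\qquad \sigma_0=1+\tfrac1\ell-\vartheta .
\]
In particular, the error at $s=\frac12$ is $O(Q^{1/2+\epsilon})$. For $k=\ell$ the two-term formula holds throughout $0<\sigma<1$.
\end{theorem}

For $k=\ell$ and $s=\frac12$ the previous exponent was $\frac{2\ell-1}{3\ell-1}$, which separates the second term only when $\ell\le6$ \cite[Theorem E]{DIPP}.

Our method also works in the setting where the conjecture was first made. Let $F$ be a function field with constant field $\mathbb F_{q_0}$. By the product formula, $\Sigma$ determines $\deg\fq_\chi$ modulo $\ell$. We let $Q=q_0^n$ with $n\to\infty$ in this residue class, keeping $q_0$ fixed.

\begin{theorem}\label{ff}
Over a function field, \eqref{asym} holds for $q_0^{\ell s}\ne q_0$, and \eqref{trans} holds, once the left side is replaced by $\sum_{\chi\in\cF_{\ell,k},\,N\fq_\chi=Q}L(s,\chi)$ and $\widetilde W$ by the constant $\ell\log q_0$. For $k=2$ one takes $\theta(\sigma)=\max\{\frac12,1-\frac{2\sigma}3\}$ and $\sigma_0=\min\{\frac56,\frac3\ell\}$. For $k\geq3$ one takes the values in Theorem \ref{kfree}.
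\end{theorem}

For squarefree conductors we do not prove Hamdar's conjecture when $\sigma\ge\sigma_0$ or $\sigma=0$. In particular, the second term at the centre remains open for $\ell\ge7$. Remark \ref{limit} shows that, for $\ell\geq5$, the conjecture cannot hold near $\sigma=1$ with polynomial uniformity in $s$.

Both main terms already appear in the work of Friedberg, Hoffstein and Lieman \cite{FHL}, who summed $L$-functions with correction factors over all moduli. The difficulty lies in the passage to squarefree moduli. For cubic characters at the centre this was done by Luo \cite{Luo}. The proofs of the cubic transition in \cite{DM,Ham} use the explicit coefficients of the cubic theta function, found over $\mathbb Q(\sqrt{-3})$ by Patterson \cite{Pat}. For general $\ell$, the method of \cite{DIPP} uses the functional equations of Kubota's Dirichlet series. The resulting convexity bounds lose a power of the sieving modulus that grows with $\ell$.

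Here is an outline of our proof. Sieving out $d^k$ leads to smooth sums
\[
\sum_{Nq\asymp X}\ \sum_{Nm\asymp Y}\sym qm\sym dm^k .
\]
We remove all their main terms at the outset, by applying three difference operators to the weight. We then view $(m,q)$ as a primitive vector in a lattice of rank two, and average the square of the sum over all lattices. A product of two residue symbols is essentially an $SL_2$-invariant of the pair of vectors, so this average can be computed exactly. Returning to our own lattice gives the bound $(XY\,Nd)^{1/2+\epsilon}$ for every $\ell$. Large $d$ are treated with the large sieve of Blomer, Goldmakher and Louvel \cite{BGL}.

These bounds continue the double Dirichlet series of the family past the point where its two polar lines cross. The two residues must then match at that point. This is the cancellation that was verified by calculation in \cite{DM,Ham}.

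The tools have classical origins. Our sums are incomplete metaplectic Eisenstein series, and Lemma \ref{pair} is a form of Kubota's theorem \cite{Kub}. Lemma \ref{variance} is a twisted version of the second moment formulas of Rogers \cite{Rog} and Schmidt \cite{Sch}. The passage from a mean square to a single point by counting matrices is familiar from the sup-norm problem \cite{IS}.

\section{Background and Preliminaries}

Sections 2--4 treat number fields and function fields together. Let $R$ be the ring of $S$-integers. We assume that $R$ is principal and, if $F$ is a number field, that $S$ contains the ramified primes. Section \ref{dds} shows that this is no restriction. Implied constants may depend on $F$, $S$, $\ell$ and $\epsilon$, and the value of $\epsilon$ may change from line to line.

\subsection{Residue symbols}

For $t\in F_S$ put $|t|=\prod_{\nu\in S}|t|_\nu$, so that $|t|=\#(R/tR)$ for $0\ne t\in R$. Fix a generator of each prime ideal of $R$, and extend this choice multiplicatively. Unless stated otherwise, sums over $m,n,d,e$ run over these generators, that is, over the nonzero ideals of $R$.

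The symbol $\sym ab$ is zero unless $a$ and $b$ are coprime. The Hilbert symbol $(a,b)_\nu$ of order $\ell$ is bimultiplicative and antisymmetric. It satisfies $(a,-a)_\nu=(a,1-a)_\nu=1$ and the product formula \cite[Chapters XII--XIII]{Weil}. We normalize it so that
\[
(a,b)_\fp=\sym b\fp^{\operatorname{ord}_\fp(a)}\qquad\text{if $\fp\notin S$ and $b$ is a unit at $\fp$.}
\]
With $(a,b)_S=\prod_{\nu\in S}(a,b)_\nu$, which is a pairing on $H$, reciprocity reads $\sym ab=(a,b)_S\sym ba$.

The group $U=R^\times/R^{\times\ell}$ has order $\ell^{\#S}$, and $H$ has order $\ell^{2\#S}$. The map $U\to H$ is injective. Indeed, the $\ell$-th root of an element of the kernel generates an unramified abelian extension in which $S$ splits, and $R$ is principal. The characters $\eta$ of $H/U$ are functions on the ideals of $R$. They are distinct Hecke characters, unramified outside $S$.

For $\Sigma'\in H$, a sum over $q\in\Sigma'$ will mean a sum over $(R\cap\Sigma')/R^{\times\ell}$. For any function $A$ on ideals, orthogonality and reciprocity give
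\begin{equation}\label{detect}
\sum_{q\in\Sigma'}\sym qmA(q)=\frac{(\Sigma',m)_S}{\ell^{\#S}}\sum_\eta\overline{\eta(\Sigma')}\sum_n\eta(n)\sym mnA(n).
\end{equation}
The family $\cF_{\ell,k}$ consists of the $\chi_q$ with $q\in\Sigma$ a $k$-th power free nonunit.

\subsection{Lattice sums}

We normalize Haar measure on $F_S$ so that the lattice $R$ has covolume $1$. A smooth function is understood to be locally constant in the nonarchimedean variables.

\begin{lemma}\label{lattice}
Let $\mathcal B\subset F_S$ be compact, and let $\Psi\in C_c^\infty(F_S)$ have integral zero. Uniformly in $\tau\in F_S^\times$,
\[
\#\{0\ne t\in R:\tau t\in\mathcal B\}\ll|\tau|^{-1},\qquad \sum_{0\ne t\in R}\Psi(\tau t)\ll1 .
\]
\end{lemma}

\begin{proof}
Since $|t|\ge1$, both quantities vanish unless $|\tau|\ll1$. By the unit theorem we may multiply $\tau$ by a unit so that $|\tau|_\nu\asymp|\tau|^{1/\#S}$ for all $\nu\in S$. The first bound then follows by comparing volumes. For the second, add the term $t=0$ and apply Poisson summation. The zero frequency vanishes, and the others contribute $O(1)$ by the rapid decay of $\widehat\Psi$.
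\end{proof}

\subsection{Hecke $L$-functions and the large sieve}

Put $\mathcal H=[2,3]$ for number fields and $\mathcal H=\{q_0^\ell\}$ for function fields. Each $h\in\mathcal H$ equals $|u|^\ell$ for some $u$ in a fixed compact subset of $F_S^\times$. For function fields this holds because there is a divisor of degree one, and every divisor is equivalent to one supported on $S$.

We write $L^{Sr}(w,\psi)$ for $L(w,\psi)$ without its Euler factors at $S$ and at the primes dividing $r$.

\begin{lemma}\label{PV}
Let $\psi$ be a Hecke character with $\psi^\ell=1$, unramified outside $S$ and the primes dividing $r$. Let $V(t)=V_0(t)-hV_0(ht)$, where $V_0\in C_c^\infty(0,\infty)$ and $h\in\mathcal H$. For all $A,X>0$,
\[
\sum_{(n,r)=1}\psi(n)V(|n|/X)\ll_{A,V_0}|r|^{1/2}(|r|/X)^A .
\]
\end{lemma}

\begin{proof}
The factor $1-h^{1-w}$ of $\widetilde V(w)$ cancels any poles of $L^{Sr}(w,\psi)$. Apply Mellin inversion, move to $\Re(w)=-A$, and use the functional equation.
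\end{proof}

A star restricts a sum to squarefree values.

\begin{lemma}\label{LS}
Let $\ell\nmid j$ and $M,N\ge1$, and let $c_n$ be complex numbers. If $F$ is a number field, then
\begin{equation}\label{LS1}
\psum_{|m|\le M}\Big|\psum_{|n|\le N}c_n\sym mn^j\Big|^2\ll(MN)^\epsilon\big(M+N+(MN)^{2/3}\big)\sum_n|c_n|^2 .
\end{equation}
For every global field $F$, every character $\eta$ of $H/U$ and $\Re(w)=\frac12$,
\begin{align}
\sum_{|m|\le M}\Big|\psum_{|n|\le N}c_n\sym mn^j\Big|^2&\ll(MN)^\epsilon\big(M+M^{1/2}N\big)\sum_n|c_n|^2,\label{LS2}\\
\sum_{|m|\le M}|L^{Sm}(w,\eta\chi_m)|^2&\ll M^{1+\epsilon}(1+|w|)^{O(1)}.\label{LS3}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{LS1} is \cite[Theorem 1.3]{BGL}. It is proved in \cite[Section 3]{BGL} for every power $j$; for quadratic symbols a stronger bound is given in \cite{GL}. The characters used there differ from our $\chi_m$ by one of the finitely many $\eta$, which can be absorbed in $c_n$.

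Let $F$ be a number field. Write $m=m_1m_2^2$ with $m_1$ squarefree, and apply \eqref{LS1} for each $m_2$. This gives \eqref{LS2}, because $(MN)^{2/3}\le M+M^{1/2}N$.

The bound \eqref{LS3} is \cite[Corollary 1.4]{BGL} with a fixed twist, and the deduction is unchanged. One reduces to $\ell$-th power free $m$. The approximate functional equation has length $M^{1/2+\epsilon}(1+|w|)^{O(1)}$. One then applies \eqref{LS2}, after taking the square part and the $S$-part out of the summation variable.

Over a function field, Weil's Riemann hypothesis implies the Lindel\"of bound, and hence \eqref{LS3}. For \eqref{LS2}, restrict $n$ to one class in $H$, apply reciprocity and open the square. For $n\ne n'$ the character $\chi_n^j\overline\chi_{n'}^j$ is ramified, so its sum over $|m|\le M$ is $O(M^{1/2}(MN)^\epsilon)$.
\end{proof}

\subsection{The double Dirichlet series}\label{dds}

Let $\theta$ be the function attached to $F$, $\ell$ and $k$ in Section 1. Put $w_s=1+\frac1\ell-s$ and
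\[
Z(s,w)=\sum_{\chi\in\cF_{\ell,k}}\frac{L(s,\chi)}{N\fq_\chi^{\,w}},\qquad
\cR=\{(s,w):\ \sigma>0,\ \Re(w)>\theta(\sigma)\}.
\]
The region $\cR$ is convex, and the series converges for $\sigma>0$ and large $\Re(w)$. The next three sections prove the following statement, in which $S$ is arbitrary.

\begin{theorem}\label{cont}
Let $F$ be a number field. Then $\cZ(s,w)=(w-1)(w-w_s)Z(s,w)$ extends holomorphically to $\cR$. It has polynomial growth in $\Im(w)$, locally uniformly in $s$ and $\Re(w)$. Moreover $\cZ(s,1)=(s-\frac1\ell)C_k(s)$.
\end{theorem}

Theorems \ref{main} and \ref{kfree} follow. The moment equals $\frac1{2\pi i}\int Z(s,w)\widetilde W(w)Q^w\,dw$ on a line far to the right, and we move this line to $\Re(w)=\theta(\sigma)+\epsilon$. For $s\ne\frac1\ell$, the poles at $w=1$ and $w=w_s$ give \eqref{asym} with
\[
D_k(s)=-\frac{\cZ(s,w_s)}{s-1/\ell}\qquad(0<\sigma<\sigma_0).
\]
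The residue of $D_k$ at $\frac1\ell$ is $-\cZ(\frac1\ell,1)=-c_k$. For $s=\frac1\ell$, the double pole at $w=1$ gives \eqref{trans}.

It suffices to prove Theorem \ref{cont} for large $S$. Suppose we add a prime $\fp$ to $S$. Up to finitely many characters, the family splits according to the class of $a$ in $F_\fp^\times/F_\fp^{\times\ell}$, and there are $\ell$ classes for each $e_\fp\in\{0,\dots,k-1\}$. So $Z$ is the sum of the new series multiplied by $N\fp^{-e_\fp w}$, plus an entire function. Formula \eqref{C} is compatible with this splitting, because
\[
\frac{1-N\fp^{-1}}{\ell(1-N\fp^{-k})}\Big(\sum_{\zeta^\ell=1}\frac1{1-\zeta N\fp^{-s}}+\ell\sum_{i=1}^{k-1}N\fp^{-i}\Big)
=\frac{1-\frac{N\fp^{k-1}-1}{N\fp^k-1}N\fp^{-\ell s}}{1-N\fp^{-\ell s}} .
\]

We end by introducing our weights. Let $\Phi_0$ be smooth and supported in $[1,2]^2$, and let $h_1,h_2,h_3\in\mathcal H$. Define the commuting operators
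\begin{align*}
\Delta_1\Phi(t_1,t_2)&=\Phi(t_1,t_2)-h_1\Phi(h_1t_1,t_2),\\
\Delta_2\Phi(t_1,t_2)&=\Phi(t_1,t_2)-h_2\Phi(t_1,h_2t_2),\\
\Delta_3\Phi(t_1,t_2)&=\Phi(t_1,t_2)-h_3^{1+1/\ell}\Phi(h_3t_1,h_3t_2).
\end{align*}
From now on $\Phi=\Delta_1\Delta_2\Delta_3\Phi_0$. Its double Mellin transform is
\begin{equation}\label{mellin}
\widetilde\Phi(w,s)=(1-h_1^{1-w})(1-h_2^{1-s})(1-h_3^{w_s-w})\,\widetilde\Phi_0(w,s).
\end{equation}
All estimates below are uniform in the $h_i$. They depend polynomially on the sup norms of finitely many derivatives of $\Phi_0$, the number of which may depend on $\epsilon$.

\section{The Twisted Double Sum}

Let $d$ be squarefree and $\Sigma'\in H$. We consider two twists:
\[
\text{(a)}\ \ \Xi(m)=\sym dm^j\ \text{ with }0<j<\ell,\qquad\qquad \text{(b)}\ \ \Xi(m)=\mathbf 1_{d\mid m}.
\]
In case (a) put $\delta=|d|$. In case (b) put $\delta=1$ and $j=0$. Define
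\[
T(X,Y;\Sigma',\Xi)=\sum_{q\in\Sigma'}\sum_m\sym qm\Xi(m)\,\Phi\Big(\frac{|q|}X,\frac{|m|}Y\Big).
\]

\begin{proposition}\label{key}
Uniformly in $X,Y>0$ and in $d$,
\[
|T(X,Y;\Sigma',\Xi)|^2\ll\delta\,XY\log(2+XY)\Big(1+\frac XY+\frac{Y}{X|d|}\Big).
\]
\end{proposition}

\subsection{The product of two symbols}

Let $G=SL_2(F_S)$ and $\Gamma=SL_2(R)$ act on row vectors from the right. In this section $v=(x,y)$ and $v'=(x',y')$, and $n=xy'-x'y$ is their determinant. Sums over $v$ and $v'$ run over the primitive vectors of $R^2$, on which $\Gamma$ acts transitively. For primitive $v$ with $x\ne0$ put $\phi(v)=\sym yx$.

If $v,v'$ are primitive and $n\ne0$, then $v'\equiv\lambda v\pmod n$ for a unique $\lambda\in(R/n)^\times$. Indeed, the pair is $\Gamma$-equivalent to $((1,0),(\lambda,n))$. Put
\[
J(v,v')=\overline{\sym\lambda n}\quad\text{if }n\ne0,\qquad J(v,v')=1\quad\text{if }n=0 .
\]
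Then $J(v\gamma,v'\gamma)=J(v,v')$ for all $\gamma\in\Gamma$.

\begin{lemma}\label{pair}
If $v,v'$ are primitive and $xx'n\ne0$, then $J(v,v')=\phi(v)\overline{\phi(v')}\,(n/x,\,x'/x)_S$.
\end{lemma}

\begin{proof}
We begin with a local identity. If $x,x',y,y'$ and $n=xy'-x'y$ lie in $F_\nu^\times$, then
\begin{equation}\label{steinberg}
(n/x,\,x'/x)_\nu=(n/y,\,y'/y)_\nu\,(-x,y)_\nu\,\overline{(-x',y')_\nu}.
\end{equation}
To see this, put $r=x'/x$ and $t=y'/y$, so that $n=xy(t-r)$. The relation $(1-r/t,r/t)_\nu=1$ gives $(t-r,r/t)_\nu=(t,-r)_\nu$. Hence the quotients $(n/x,r)_\nu/(n/y,t)_\nu$ and $(-x,y)_\nu/(-xr,yt)_\nu$ both equal $(y,r)_\nu(t,x)_\nu(t,-r)_\nu$.

Now let $\fp\notin S$. We claim that $B_\fp=(n/x,x'/x)_\fp$ is the factor at $\fp$ of $\phi(v)\overline{\phi(v')}\sym\lambda n$.
\begin{itemize}
\item If $\fp\nmid xx'$, this holds because $x'/x\equiv\lambda\pmod\fp$ whenever $\fp\mid n$.
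\item If $\fp\mid x$ and $\fp\nmid x'$, then $n$ is a unit at $\fp$ and $B_\fp=(x,-n/x')_\fp$. Here $-n/x'\equiv y\pmod\fp$.
\item If $\fp\nmid x$ and $\fp\mid x'$, then $n$ is a unit at $\fp$ and $B_\fp=\overline{(x',n/x)_\fp}$. Here $n/x\equiv y'\pmod\fp$.
\item If $\fp$ divides $x$ and $x'$, then $y,y'$ are units at $\fp$ and $y'/y\equiv\lambda\pmod\fp$. The claim is then \eqref{steinberg}.
\end{itemize}
The product formula completes the proof.
\end{proof}

\subsection{The mean square over lattices}

Fix a class $\Sigma''\in H$, viewed as an open subset of $F_S^\times$. We call $f$ \emph{admissible} if
\begin{equation}\label{adm}
f(v)=f_0(v)-|u|^{\ell+1}f_0(u^\ell v)\qquad\text{with }f_0\in C_c^\infty(\Sigma''\times F_S^\times),\ u\in F_S^\times .
\end{equation}
Such an $f$ is also supported in $\Sigma''\times F_S^\times$.

Let $\omega=\sym\cdot d^j$, a character of $(R/d)^\times$. Let $\mathcal V$ be the space of functions $\xi$ on the primitive vectors of $(R/d)^2$ with $\xi(tv)=\omega(t)\xi(v)$ for $t\in(R/d)^\times$. We give it the inner product $\langle\xi,\xi'\rangle=\sum_{\mathbb P^1(R/d)}\xi\overline{\xi'}$. For $\gamma\in\Gamma$ put $\xi_\gamma(v)=\xi(v\gamma^{-1})$; the map $\xi\mapsto\xi_\gamma$ is unitary.

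For admissible $f$, $z\in F_S^{\times\ell}$, $\xi\in\mathcal V$ and $g\in G$, consider the finite sum
\[
P(\xi,g)=\sum_{v,v'}J(v,v')\,\xi(v)\overline{\xi(v')}\,f(vg/z)\overline{f(v'g/z)} .
\]
The invariance of $J$ gives
\begin{equation}\label{equiv}
P(\xi,\gamma g)=P(\xi_\gamma,g)\qquad(\gamma\in\Gamma).
\end{equation}

\begin{lemma}\label{positive}
For each $g$ there is a linear form $\Lambda_g$ on $\mathcal V$ with $P(\xi,g)=|\Lambda_g(\xi)|^2$. If every $v$ with $f(vg/z)\ne0$ has $x\in\Sigma''$, one may take $\Lambda_g(\xi)=\sum_v\phi(v)\xi(v)f(vg/z)$.
\end{lemma}

\begin{proof}
Only finitely many $v$ contribute. By \eqref{equiv} we may replace $g$ by $\gamma g$, for a suitable lower unipotent $\gamma$, and assume that all of them have $x\ne0$.

Let $c=(c_\nu)$ be the lower left entry of $g$. For contributing $v,v'$, let $\tilde x,\tilde x'$ be the first coordinates of $vg,v'g$. Both lie in $\Sigma''$, so $\tilde x'/\tilde x\in F_S^{\times\ell}$. Also $x\tilde x'-x'\tilde x=cn$. Put
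\[
E(v)=\prod_{\nu\in S,\ c_\nu\ne0}(c_\nu,x)_\nu\,(-x,\tilde x)_\nu .
\]
We claim that $J(v,v')=\phi(v)E(v)\overline{\phi(v')E(v')}$, which proves the first statement.

Suppose $n\ne0$. If $c_\nu=0$, then $x'/x=\tilde x'/\tilde x$ in $F_\nu$, so $(n/x,x'/x)_\nu=1$. If $c_\nu\ne0$, then \eqref{steinberg}, with $\tilde x,\tilde x'$ in place of $y,y'$, gives
\[
(c_\nu n/x,\,x'/x)_\nu=(-x,\tilde x)_\nu\overline{(-x',\tilde x')_\nu}.
\]
Thus $(n/x,x'/x)_S=E(v)\overline{E(v')}$, and Lemma \ref{pair} gives the claim. If $n=0$, then $v'$ is $v$ times an element of $R^\times\cap F_S^{\times\ell}=R^{\times\ell}$. So $\phi(v')=\phi(v)$ and $E(v')=E(v)$, and the claim holds again.

If all contributing $x$ lie in $\Sigma''$, the Hilbert symbol in Lemma \ref{pair} is trivial. Then $J(v,v')=\phi(v)\overline{\phi(v')}$, which gives the second statement.
\end{proof}

The norm $\|\Lambda_g\|^2$ is the sum of $P(\xi,g)$ over an orthonormal basis of $\mathcal V$. By \eqref{equiv} it is a function on $\Gamma\backslash G$.

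\begin{lemma}\label{variance}
For admissible $f$, uniformly in $z$ and $d$,
\[
\int_{\Gamma\backslash G}\|\Lambda_g\|^2\,dg\ll_f|z|^2\log(2+|z|).
\]
\end{lemma}

\begin{proof}
Summing $\xi(v)\overline{\xi(v')}$ over an orthonormal basis gives $\overline{\omega(\lambda)}$ if $v'\equiv\lambda v\pmod d$, and gives $0$ if $d\nmid n$. Almost every $g\in G$ has rows $(x,y)$ and $t(x,y)+(0,1/x)$, and in these coordinates we take $dg=dx\,dy\,dt$.

The pairs with $n=0$ have $v'=\varepsilon v$, where the unit $\varepsilon$ lies in a finite set determined by the support of $f$. By unfolding, they contribute
\[
\ll\int_{\Gamma\backslash G}\sum_v|f(vg/z)|\,dg=\int_{F_S^2}|f(v/z)|\,dv\ll|z|^2 .
\]

On the remaining pairs $\Gamma$ acts freely, with representatives $((1,0),(\lambda,n))$ for $0\ne n\in R$ and $\lambda\in(R/n)^\times$. We unfold, substitute $r=\lambda+nt$, and rescale the first row by $z$. These pairs then contribute exactly
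\begin{equation}\label{off}
|z|^2\sum_{0\ne n\in dR}\rho\Big(\frac n{z^2}\Big)\,\frac1{|n|}\sum_{\lambda\in(R/n)^\times}\overline{\sym{\lambda}{nd^j}},
\end{equation}
where
\[
\rho(n)=\int_{F_S^2}\int_{F_S}f(x,y)\overline{f(rx,\,ry+n/x)}\,dr\,dx\,dy .
\]
Define $\rho_0$ in the same way, with $f_0$ in place of the second $f$. The variables $x$ and $r$ are confined to compact subsets of $F_S^\times$, so $\rho,\rho_0\in C_c^\infty(F_S)$. By \eqref{adm} we have $\rho(n)=\rho_0(n)-|u|\rho_0(u^\ell n)$. Therefore
\begin{equation}\label{meanzero}
\int_{F_S}\rho(\alpha t^\ell)\,dt=0\qquad\text{for every }\alpha\in F_S^\times .
\end{equation}

The sum over $\lambda$ in \eqref{off} vanishes unless $nd^jR$ is the $\ell$-th power of an ideal. Since $d\mid n$, this means that $n=\varepsilon d^{\ell-j}t^\ell$, with $0\ne t\in R$ and $\varepsilon$ in a fixed set of representatives of $U$. Each such $n$ has exactly $\ell$ representations. For these $n$, the sum over $\lambda$ divided by $|n|$ equals
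\[
\prod_{\fp\mid d}\Big(1-\frac1{N\fp}\Big)\sum_{e\mid t,\ (e,d)=1}\frac{\mu(e)}{|e|}.
\]
So the absolute value of \eqref{off} is at most
\[
|z|^2\sum_\varepsilon\sum_e\frac1{|e|}\,\Big|\sum_{0\ne t\in R}\rho\Big(\frac{\varepsilon d^{\ell-j}e^\ell}{z^2}\,t^\ell\Big)\Big| .
\]
Write $\varepsilon d^{\ell-j}e^\ell/z^2=\alpha\tau^\ell$, with $\alpha$ in a fixed set of representatives of $H$. By \eqref{meanzero}, Lemma \ref{lattice} applies to $\Psi(t)=\rho(\alpha t^\ell)$, so the inner sum is $O(1)$. It vanishes unless $|e|^\ell\ll|z|^2$. Summing over $e$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We first pass from ideals to vectors. By the unit theorem there is a smooth function $\psi$ on $F_S^\times$ with $\sum_{\varepsilon\in R^{\times\ell}}\psi(\varepsilon t)=1$, whose support meets each set $\{A^{-1}\le|t|\le A\}$ in a compact set. Choose $z,a\in F_S^{\times\ell}$ with $|za|\asymp Y$ and $|z/a|\asymp X$, and put $g_0=\operatorname{diag}(a^{-1},a)$. For $\Sigma''\in H$ set
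\[
f_0(x,y)=(\Delta_1\Delta_2\Phi_0)\Big(\frac{|zy/a|}X,\frac{|zax|}Y\Big)\psi(x)\psi(y)\mathbf 1_{\Sigma''}(x)\mathbf 1_{\Sigma'}(y).
\]
Define $f$ by \eqref{adm}, with $|u|^\ell=h_3$. These functions have support in a fixed compact set, have bounded derivatives, and are uniformly locally constant at the nonarchimedean places.

Let $\xi\in\mathcal V$ be $\xi(v)=\sym xd^j$ in case (a), and $\xi(v)=\mathbf 1_{d\mid x}$ in case (b). By reciprocity, $\Xi(x)$ and $\xi(v)$ agree for $x\in\Sigma''$, up to a constant root of unity. Every dilate of $\psi$ is again a partition of unity, and this applies to each of the two terms of $f$. Hence $T(X,Y;\Sigma',\Xi)$ is a linear combination over $\Sigma''\in H$, with bounded coefficients, of the values $\Theta(g_0)$, where
\[
\Theta(g)=\sum_{v:\ x\neq0}\phi(v)\xi(v)f(vg/z).
\]

Let $\Omega$ be a small fixed neighbourhood of the identity in $G$, whose nonarchimedean part is a compact open subgroup fixing $f$. For $g\in g_0\Omega$, every contributing $v$ has $x\in\Sigma''$. So $|\Theta(g)|^2=P(\xi,g)$ on $g_0\Omega$, by Lemma \ref{positive}.

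The Sobolev inequality on $\Omega$ bounds $|\Theta(g_0)|^2$ by the integrals over $g_0\Omega$ of $|\mathcal D\Theta|^2$, for finitely many left-invariant differential operators $\mathcal D$. Over a function field only $\mathcal D=1$ is needed. Applying $\mathcal D$ replaces $f$ by a derivative along the action of $G$. This derivative is again admissible, since $G$ commutes with scalars. It therefore suffices to bound, for admissible $f$,
\[
I=\int_{g_0\Omega}P(\xi,g)\,dg=\int_{\Gamma\backslash G}\ \sum_{\gamma:\ \gamma g\in g_0\Omega}|\Lambda_g(\xi_\gamma)|^2\,dg .
\]

The largest eigenvalue of a Gram matrix is at most its largest absolute row sum. So the inner sum is at most $\|\Lambda_g\|^2\max_\gamma\sum_{\gamma'}|\langle\xi_\gamma,\xi_{\gamma'}\rangle|$, where $\gamma g$ and $\gamma'g$ lie in $g_0\Omega$. We have $\langle\xi_\gamma,\xi_{\gamma'}\rangle=\langle\xi_{\gamma\gamma'^{-1}},\xi\rangle$ and $|z|^2\asymp XY$. Lemma \ref{variance} now gives
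\begin{equation}\label{count}
I\ll XY\log(2+XY)\sum_{\gamma\in\Gamma\cap g_0\Omega\Omega^{-1}g_0^{-1}}|\langle\xi_\gamma,\xi\rangle| .
\end{equation}

Conjugation by $g_0$ preserves diagonal entries, and $R$ is discrete in $F_S$. For small $\Omega$, the matrices in \eqref{count} therefore have both diagonal entries equal to $1$. Since their determinant is $1$, they are triangular. Thus, for a fixed compact $\mathcal B\subset F_S$,
\[
\gamma=\begin{pmatrix}1&b\\0&1\end{pmatrix}\text{ with }b\in a^{-2}\mathcal B,\qquad\text{or}\qquad
\gamma=\begin{pmatrix}1&0\\b&1\end{pmatrix}\text{ with }b\in a^{2}\mathcal B .
\]

Note that $|a|^2\asymp Y/X$ and $\|\xi\|^2=\delta$. By Lemma \ref{lattice}, the upper triangular matrices contribute $O(\delta(1+X/Y))$ to the sum in \eqref{count}. For the lower triangular ones we have
\[
\langle\xi_\gamma,\xi\rangle=\delta\,\mathbf 1_{d\mid b}.
\]
In case (a), the inner product is $\sum_{y\bmod d}\sym{1-by}d^j$, and $\sym\cdot\fp^j$ is nontrivial for each $\fp\mid d$. In case (b), only the point $(0,1)$ of $\mathbb P^1(R/d)$ contributes. By Lemma \ref{lattice}, the lower triangular matrices contribute $O(\delta(1+Y/(X|d|)))$. This proves the proposition.\qed

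\section{The Sieved Sum}

We now estimate
\[
T(Q,Y)=\sum_{\substack{q\in\Sigma\\ q\text{ $k$-th power free}}}\ \sum_m\sym qm\Phi\Big(\frac{|q|}Q,\frac{|m|}Y\Big).
\]
This sum is empty unless $Q,Y\gg1$. Lemma \ref{PV}, applied to the sum over $m$, gives
\begin{equation}\label{far}
T(Q,Y)\ll_AQ^{3/2}(Q/Y)^A .
\end{equation}

\begin{proposition}\label{sieved}
Let $Y\le Q^{1+\epsilon}$.
\begin{enumerate}
\item If $k\ge3$, then $T(Q,Y)\ll Q^{\vartheta+\epsilon}Y^{1-\vartheta}$.
\item If $k=2$, then $T(Q,Y)\ll Q^\epsilon\min\{Q,\ Q^{1/2}Y^{3/4}\}$.
\item If $k=2$, $\ell\ge4$ and $F$ is a number field, then also $T(Q,Y)\ll Q^{8/11+\epsilon}Y^{4/11}$.
\end{enumerate}
\end{proposition}

\subsection{Small divisors}

By M\"obius inversion, $T(Q,Y)=\sum_{|d|\ll Q^{1/k}}\mu(d)T_d$, where
\[
T_d=\sum_{q\in d^{-k}\Sigma}\ \sum_m\sym qm\sym dm^k\Phi\Big(\frac{|q|}X,\frac{|m|}Y\Big),\qquad X=\frac Q{|d|^k}.
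\]
If $k<\ell$, this is a sum of type (a). If $k=\ell$, then $\sym dm^k=\sum_{e\mid d}\mu(e)\mathbf 1_{e\mid m}$. So $T_d$ is a combination of $O(Q^\epsilon)$ sums of type (b), with moduli $e\mid d$. In type (a) we put $e=d$.

Each of these sums is $O(Q^{-10})$ unless
\begin{equation}\label{range}
Q^{-\epsilon}X\le Y\le Q^\epsilon X|e| .
\end{equation}
If the first inequality fails, apply \eqref{detect} and Lemma \ref{PV} to the sum over $q$, with $r=m$. If the second fails, apply Lemma \ref{PV} to the sum over $m$ with $r=qd$ in type (a), and to the sum over $m/e$ with $r=q$ in type (b).

In the range \eqref{range}, the last factor in Proposition \ref{key} is $O(Q^\epsilon)$. Hence
\begin{equation}\label{Td}
T_d\ll Q^\epsilon(QY)^{1/2}\times\begin{cases}|d|^{(1-k)/2}&k<\ell,\\ |d|^{-\ell/2}&k=\ell,\end{cases}
\end{equation}
and we may restrict $d$ to
\[
|d|^k\ge Q^{1-\epsilon}/Y,\qquad |d|^{k-1}\le Q^{1+\epsilon}/Y .
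\]
For $k\ge3$, summing \eqref{Td} under the first restriction gives $Q^\epsilon(QY)^{1/2}(Q/Y)^{\vartheta-1/2}$. This is part (1).

From now on $k=2$. For every $D\ge1$, \eqref{Td} gives
\begin{equation}\label{head}
\sum_{|d|\le D}|T_d|\ll Q^\epsilon(QYD)^{1/2}.
\end{equation}
By the second restriction, $T(Q,Y)\ll Q^{1+\epsilon}$. This is the first bound in part (2).

\subsection{Large divisors}

By \eqref{head}, the terms with $|d|\le Y^{1/2}$ contribute $O(Q^{1/2+\epsilon}Y^{3/4})$. Consider a dyadic range $D<|d|\le2D$ with $D\ge Y^{1/2}$.

We apply \eqref{detect} to the variable $qd^2\in\Sigma$, and use Mellin inversion in the first variable of $\Phi$. The operator $\Delta_1$ cancels the poles, so we may move to $\Re(w)=\frac12$. For any $A>0$, the contribution of the range is
\[
\ll_AQ^{1/2}\sum_\eta\int_{(1/2)}\sum_{|m|\ll Y}|L^{Sm}(w,\eta\chi_m)|\,\Big|\sum_{D<|d|\le2D}\frac{\mu(d)\eta(d)^2}{|d|^{2w}}\sym md^2\Big|\,\frac{|dw|}{(1+|w|)^A}.
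\]
Since $\ell\nmid2$, we can use \eqref{LS2} with $j=2$. Together with Cauchy--Schwarz and \eqref{LS3}, it bounds the above by
\[
Q^{1/2+\epsilon}\,Y^{1/2}\Big(\frac{Y+Y^{1/2}D}D\Big)^{1/2}\ll Q^{1/2+\epsilon}Y^{3/4}.
\]
There are $O(Q^\epsilon)$ dyadic ranges, so part (2) follows.

\subsection{The dual sum}

For part (3), let $F$ be a number field and $\ell\ge4$. We claim that for $D\ge1$,
\begin{equation}\label{tail}
\sum_{|d|>D}\mu(d)T_d\ll Q^\epsilon\big(Q^{3/2}D^{-2}+QD^{-1/2}+(Q/D)^{4/3}\big).
\end{equation}
The saving comes from the way a root number couples the factors of a modulus that is not squarefree. This coupling also plays a role in \cite{dF}.

The left side of \eqref{tail} equals
\[
\sum_{q\in\Sigma}M_D(q)\sum_m\sym qm\Phi\Big(\frac{|q|}Q,\frac{|m|}Y\Big),\qquad M_D(q)=\sum_{d^2\mid q,\ |d|>D}\mu(d).
\]
Write $q=ab^2c$ with pairwise coprime factors. Here $a$ and $b$ are our chosen generators of squarefree ideals, and $c$ is cubefull and is taken modulo $R^{\times\ell}$. The weight $M_D(q)$ is $O(Q^\epsilon)$ and does not depend on $a$. It vanishes unless $|b^2c|>D^2$.

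Restrict to dyadic ranges $|a|\asymp A$, $|b|\asymp B$, $|c|\asymp C$, with $AB^2C\asymp Q$. Fix the classes of $a$ and $b$ in $H$, and fix one of the $O(C^{1/3})$ values of $c$.

Apply Mellin inversion in both variables, on the lines $\Re(w)=0$ and $\Re(s)=2$. The sum over $m$ becomes $L^{Sc}(s,\chi_q)$. Move to $\Re(s)=-\epsilon$, where $\Delta_2$ cancels a possible pole on the way, and use the functional equation
\[
L(s,\chi_q)=\varepsilon(\chi_q)\,(N\mathfrak f_q)^{1/2-s}\,\mathcal X(s)\,L(1-s,\overline\chi_q).
\]
The factor $\mathcal X(s)$ depends only on $F$, which is totally complex, and it has polynomial growth. The conductor satisfies $N\mathfrak f_q=N_0|ab|$, where $N_0\ll C^{1/3}$ is fixed.

We now separate $a$ from $b$. The local components of $\chi_q$ at $S$ are determined by $\Sigma$. For $\fp\notin S$ we have $\chi_q(\fp)=\chi_a(\fp)\chi_b(\fp)^2\chi_c(\fp)$. Expand the absolutely convergent series $L(1-s,\overline\chi_q)$ and the removed Euler factors. Each term is a bounded function of $a$ times a bounded function of $b$, and the coefficients have total mass $O(Q^\epsilon)$.

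It remains to treat the root number, which is a product of local factors. At $\fp\notin S$, twisting a character of conductor exponent $i\in\{0,1\}$ by an unramified character $\psi$ multiplies the local factor by $\psi(\fp)^i$ \cite[Section 3.2]{Tate}. Applying this at the primes dividing $a$, $b$ and $c$, we find
\[
\varepsilon(\chi_q)=\alpha(a)\beta(b)\sym ba^2\sym ab=\alpha(a)\beta(b)\,(b,a)_S^2\sym ab^3 .
\]
Here $\alpha$ and $\beta$ have modulus $1$ and may depend on $c$, while $(b,a)_S$ is fixed. The last symbol also enforces the coprimality of $a$ and $b$.

Since $\ell\nmid3$, Cauchy--Schwarz and \eqref{LS1} apply to the sum over $a$ and $b$. After summing over $c$, the dyadic range contributes
\[
\ll Q^\epsilon\,C^{1/3}\,(ABC^{1/3})^{1/2}\,(AB)^{1/2}\big(A+B+(AB)^{2/3}\big)^{1/2}.
\]
Put $B'=BC^{1/2}$. Then $B'\gg D$, $B\ll B'$ and $A\asymp Q/B'^2$. So this contribution is
\[
\ll Q^\epsilon\,\frac Q{B'}\Big(\frac Q{B'^2}+B'+\Big(\frac Q{B'}\Big)^{2/3}\Big)^{1/2}.
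\]
The right side decreases with $B'$, and \eqref{tail} follows.

Suppose that $Q^{1/5}\le Y\le Q^{3/4}$, and take $D=(Q^5/Y^3)^{1/11}$ in \eqref{head} and \eqref{tail}. Then
\[
(QYD)^{1/2}=(Q/D)^{4/3}=Q^{8/11}Y^{4/11}.
\]
The other two terms are $Q^{13/22}Y^{6/11}$ and $Q^{17/22}Y^{3/22}$, and they are no larger. For the remaining $Y$, part (3) follows from part (2). This completes the proof of Proposition \ref{sieved}.\qed

\section{The Main Terms}\label{mainterms}

We now prove Theorem \ref{cont}. The factor $L_S(s)$ is holomorphic for $\sigma>0$, so we may remove it from $Z$ and from $C_k$. We do so without changing notation.

\subsection{Analytic continuation}\label{ac}

Let $Z_1$ be $Z$ together with the term coming from a unit $q\in\Sigma$, if there is one. For $\sigma>1$ and $\Re(w)>1$,
\begin{equation}\label{integral}
\widetilde\Phi(w,s)Z_1(s,w)=\int_0^\infty\!\!\int_0^\infty T(Q,Y)\,Q^{-w}Y^{-s}\,\frac{dQ}Q\frac{dY}Y .
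\end{equation}
Write $Y=Q^y$. Proposition \ref{sieved} says that $T(Q,Y)\ll Q^{t(y)+\epsilon}$, where $t$ is piecewise linear on $[0,1]$. In its three cases, the vertices $(y,t(y))$ are
\begin{align*}
&(1)\quad (0,\vartheta),\ (1,1);\\
&(2)\quad (0,\tfrac12),\ (\tfrac23,1),\ (1,1);\\
&(3)\quad (0,\tfrac12),\ (\tfrac{10}{17},\tfrac{16}{17}),\ (\tfrac34,1),\ (1,1).
\end{align*}
In each case $\max_y(t(y)-\sigma y)=\theta(\sigma)$ for $\sigma>0$. The range $Y>Q^{1+\epsilon}$ is covered by \eqref{far}. So the integral in \eqref{integral} converges absolutely on $\cR$ and is holomorphic there. It is bounded when the real parts of $s$ and $w$ stay in a compact subset of the allowed region.

Let $F$ be a number field and $(s_0,w_0)\in\cR$. Choose $\Phi_0(t_1,t_2)=V(t_1)V(t_2)t_1^{-w_0}t_2^{-s_0}$, with a fixed bump function $V$ normalized so that $\widetilde\Phi_0(w_0,s_0)=1$. The derivatives of $\Phi_0$ grow polynomially in $|s_0|+|w_0|$.

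For any $\zeta$ in a fixed vertical strip, there is an $h\in[2,3]$ with $|(1-h^\zeta)/\zeta|\gg(1+|\zeta|)^{-1}$. For bounded $\zeta$ this follows by compactness, and otherwise we can arrange that $h^{i\Im(\zeta)}=-1$. Choose $h_1,h_2,h_3$ in this way for the three factors in \eqref{mellin}. Then \eqref{integral} shows that $(s-1)(w-1)(w-w_s)Z_1(s,w)$ is holomorphic at $(s_0,w_0)$, with a polynomial bound. The same then holds with $Z$ in place of $Z_1$.

For large $\Re(w)$, the series $Z(s,w)$ is holomorphic at $s=1$. So $(s-1)\cZ(s,w)$ vanishes identically on $s=1$, and we may divide by $s-1$.

\subsection{The residue at $w=1$}\label{res}

By \eqref{detect}, for large $\sigma$,
\[
Z_1(s,w)=\frac1{\ell^{\#S}}\sum_\eta\overline{\eta(\Sigma)}\sum_m\frac{(\Sigma,m)_S}{|m|^s}\,\frac{L^{Sm}(w,\eta\chi_m)}{L^{Sm}(kw,(\eta\chi_m)^k)} .
\]
By the convexity bound, this series converges locally uniformly near $w=1$ after multiplication by $w-1$. A term has a pole at $w=1$ exactly when $\eta\chi_m$ is trivial, that is, when $m$ is an $\ell$-th power and $\eta=1$. The residue is therefore
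\[
\frac{\zeta_S^*}{\ell^{\#S}\zeta^S(k)}\sum_m\frac1{|m|^{\ell s}}\prod_{\fp\mid m}\frac{1-N\fp^{-1}}{1-N\fp^{-k}} .
\]
Comparing Euler factors shows that this is \eqref{C} without the factor $L_S(s)$. So $\cZ(s,1)=(s-\frac1\ell)C_k(s)$ for large $\sigma$. Since $\theta(\sigma)<1$, the identity extends to $\sigma>0$ by analytic continuation. This proves Theorem \ref{cont}.\qed

\begin{remark}\label{limit}
Let $k=2$, $\ell\ge5$ and $\frac34+\frac1\ell<\sigma_1\le1$, and let $R$ be principal. We show that the formula
\[
\sum_{\chi\in\cF_\ell}L(s,\chi)W(N\fq_\chi/Q)=C_2(s)\widetilde W(1)Q+O\big((1+|s|)^AQ^{1+1/\ell-\sigma_1}\big)
\]
cannot hold on the line $\sigma=\sigma_1$ for all $\Sigma$ and $W$.

Suppose it does. Integrate it against $\widetilde V(s)$, where $V$ is smooth, supported in $(\frac12,\frac32)$, and $V(1)=1$. This extracts the first Dirichlet coefficient. Summing over $\Sigma$, we obtain a smooth count of the squarefree ideals of $R$ with an error exponent below $\frac14$. Then $w=1$ is the only pole of $\zeta^S(w)/\zeta^S(2w)$ with $\Re(w)\ge\frac14$.

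Now let $\varrho$ be a zero of $\zeta_F$ with $\Re(\varrho)\ge\frac12$ and least positive ordinate. By minimality and the functional equation, $\zeta_F(\varrho/2)\ne0$. So $\varrho/2$ is another pole, a contradiction.
\end{remark}

\section{The Function Field Case}

Let $F$ be a function field, so that $h_1=h_2=h_3=q_0^\ell$. The reduction to large $S$, Proposition \ref{sieved}(1)--(2), the convergence of \eqref{integral}, and Section \ref{res} all apply as written. With $\Phi_0$ chosen as in Section \ref{ac}, they show that
\[
(1-q_0^{\ell(1-s)})(1-q_0^{\ell(1-w)})(1-q_0^{\ell(w_s-w)})\,Z(s,w)
\]
is holomorphic on $\cR$. Every $\chi\in\cF_{\ell,k}$ is ramified, so $L(s,\chi)$ is entire. The first factor can therefore be dropped, exactly as $s-1$ was.

Let $Q=q_0^n$, with $n$ in the class modulo $\ell$ determined by $\Sigma$. Then $Z(s,w)Q^w$ is periodic in $w$, with period $2\pi i/(\ell\log q_0)$, and
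\[
\sum_{\substack{\chi\in\cF_{\ell,k}\\ N\fq_\chi=Q}}L(s,\chi)=\frac{\ell\log q_0}{2\pi i}\int Z(s,w)Q^w\,dw .
\]
The integral is over one period of a vertical line far to the right. Move it to $\Re(w)=\theta(\sigma)+\epsilon$, where it is $O(Q^{\theta(\sigma)+\epsilon})$.

Modulo the period, the only possible poles crossed are $w=1$ and, when $\sigma<\sigma_0$, $w=w_s$. If $q_0^{\ell s}\ne q_0$, they are distinct and at most simple. The residue of $Z$ at the first is $C_k(s)$, and the residue at the second defines $D_k(s)$. At $s=\frac1\ell$ they merge into a double pole with leading coefficient $c_k$. This proves Theorem \ref{ff}.\qed

\end{document}
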